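\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SSS}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[Lacunary maximal operators with singular measures]{Weak type estimates for lacunary maximal operators with singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lacunary maximal operator of a singular measure with polynomial Fourier decay can be of weak type $(1,1)$. For every $d\geq1$ and $d/2<\alpha<d$, this holds almost surely for the natural measure on $\alpha$-dimensional fractal percolation in $\R^d$. Seeger and Wright pointed out in 2011 that no such singular measure was known. The proof rests on a capacity estimate that holds for all functions simultaneously.

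We also settle two Hardy space problems of Seeger and Wright in the negative. The $H^1\to L^{1,\infty}$ estimate fails for the lacunary maximal operator of the torus $\SSS^1\times\SSS^1\subset\R^4$, and for the maximal function along $(t,t^2,t^3)$.
\end{abstract}

\maketitle

\section{Introduction}

Given a finite positive Borel measure $\mu$ with compact support in $\R^d$, write $\mu_k$ for its image under $y\mapsto2^ky$, and consider the \emph{lacunary maximal operator}
$$
 M_\mu f(x):=\sup_{k\in\Z}|f*\mu_k(x)|.
$$
By a theorem of Duoandikoetxea and Rubio de Francia \cite{DR}, $M_\mu$ is bounded on $L^p(\R^d)$ for all $p>1$ as soon as
\begin{equation}\label{eq:decay}
 |\widehat\mu(\xi)|\leq C(1+|\xi|)^{-\varepsilon}
\end{equation}
for some $\varepsilon>0$. This paper concerns the endpoint inequality
\begin{equation}\label{eq:weak}
 |\{x\in\R^d:M_\mu f(x)>\lambda\}|\leq\frac{C_\mu}{\lambda}\|f\|_{L^1(\R^d)},
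 \qquad f\in L^1(\R^d),\quad\lambda>0.
\end{equation}

Seeger and Wright \cite{SW} asked whether \eqref{eq:decay} implies \eqref{eq:weak}; see also Wright's problems in \cite{GOPSS}. They observed that, among \emph{singular} measures satisfying \eqref{eq:decay}, neither a counterexample nor an example was known. Counterexamples have now been found by Zhou \cite{Zhou}, by Cen, Hong, and Wu \cite{CHW}, and by Fu, Wang, and Zhu \cite{FWZ}. These leave open the possibility that \eqref{eq:weak} fails for every such measure. Our main \emph{goal} is to show that it does not. In fact, \eqref{eq:weak} is typical in a classical family of random fractal measures, whose definition is recalled in Section~\ref{sec:percolation}.

\begin{thm}\label{thm:main}
Let $d\geq1$ and $d/2<\alpha<d$, and let $\mu$ be the natural measure on dyadic fractal percolation in $[0,1]^d$ with retention probability $2^{\alpha-d}$. Almost surely, \eqref{eq:decay} holds for every $\varepsilon<\min\{\alpha/2,1\}$, and $M_\mu$ is of weak type $(1,1)$.

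In particular, there is a probability measure $\mu$ with polynomial Fourier decay, whose support is a compact set of Hausdorff dimension $\alpha$, such that \eqref{eq:weak} holds and
$$
 \lim_{k\to-\infty}\int f(x-2^ky)\,d\mu(y)=f(x)\quad\text{a.e.}
 \qquad\text{for every }f\in L^1_{\rm loc}(\R^d).
$$
\end{thm}

We emphasize that the exceptional event does not depend on $f$.

Earlier estimates for singular measures satisfying \eqref{eq:decay} require more of $f$ than integrability. For the sphere, Calder\'on \cite{Calderon} treated $L^p$ with $p>1$, and Christ \cite{Christ} treated the Hardy space $H^1$. Seeger, Tao, and Wright \cite{STW} reached $L\log\log L$, and Cladek and Krause \cite{CK} came close to $L\log\log\log L$. For random Cantor measures, \L aba and Pramanik \cite{LP} proved maximal estimates with $p>1$, even for continuous dilations. Weak type $(1,1)$ bounds are known for averages over certain sparse sets of integers, by work of Urban and Zienkiewicz \cite{UZ}, LaVictoire \cite{LaV}, and Christ \cite{ChristSparse}. The integers, however, have a smallest scale, so the difficulty described below does not arise there.

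The counterexamples in \cite{Zhou,CHW} also violate the weaker estimate $H^1\to L^{1,\infty}$. Those measures are rough, and for smooth ones Seeger and Wright \cite[Section~1, Open problems (b) and (c)]{SW} asked two further questions. Does $M_\mu$ map $H^1$ to $L^{1,\infty}$ for every manifold of finite type? Does Christ's theorem \cite{Christ} for the parabola extend to $(t,t^2,t^3)$? To state the latter, put $\gamma(t):=(t,t^2,\ldots,t^d)$ and
$$
 \mathcal M_\gamma f(x):=\sup_{k\in\Z}\Big|2^{-k}\int_0^{2^k}f(x-\gamma(t))\,dt\Big|,
 \qquad
 \mathcal H_\gamma f(x):=\mathrm{p.v.}\int_\R f(x-\gamma(t))\,\frac{dt}t.
$$
We use atomic Hardy norms. An atom has integral zero, is supported in a box $Q$, and is bounded by $|Q|^{-1}$. For $H^1$ the boxes are cubes, and for the anisotropic space $H^1_\gamma$ they are translates of $\prod_{j=1}^d[-r^j,r^j]$. Christ proved that $\mathcal M_\gamma$ and $\mathcal H_\gamma$ map $H^1_\gamma$ to $L^{1,\infty}$ when $d=2$. Our second theorem answers both questions.

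\begin{thm}\label{thm:hardy}
\leavevmode
\begin{enumerate}
\item[(a)] If $d\geq3$, then neither $\mathcal M_\gamma$ nor $\mathcal H_\gamma$ is bounded from $H^1_\gamma(\R^d)$ to $L^{1,\infty}(\R^d)$.
\item[(b)] If $\mu$ is surface measure on $\SSS^1\times\SSS^1\subset\R^4$, then $M_\mu$ is not bounded from $H^1(\R^4)$ to $L^{1,\infty}(\R^4)$.
\end{enumerate}
\end{thm}

The torus in (b) is real analytic and of finite type, and its surface measure satisfies \eqref{eq:decay} with $\varepsilon=1/2$.

\begin{rem}
The hypothesis $\alpha>d/2$ corresponds to the density threshold in \cite{LaV}. It is used in Lemma~\ref{lem:correlation} and Proposition~\ref{prop:capacity}. We do not know whether Theorem~\ref{thm:main} holds for $\alpha\leq d/2$.
\end{rem}

Here is the \emph{main difficulty} in Theorem~\ref{thm:main}. In the method of \cite{STW}, a piece of $f$ is estimated in $L^2$ at large scales, and its averages at small scales are discarded on an exceptional set. The first estimate is governed by Riesz energy and the second by Hausdorff content. Energy is a sum over scales, whereas content detects only the largest term, so an unbounded number of dilations escape both estimates. We close this gap by controlling the small scales with \emph{capacity} (Proposition~\ref{prop:capacity}). For one fixed set, such a bound holds on average by a theorem of Lyons. The new point is to obtain it for all functions at once, including those adapted to the realization of $\mu$. This is done one generation at a time, using a uniform sampling inequality (Lemma~\ref{lem:sampling}).

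Section~\ref{sec:measure} constructs the measure and establishes its almost sure properties. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} by a deterministic argument. Section~\ref{sec:hardy}, which can be read independently, contains the proof of Theorem~\ref{thm:hardy}.

As usual, $a\lesssim b$ means $a\leq Cb$, and $a\simeq b$ means $a\lesssim b\lesssim a$. In Sections~\ref{sec:measure} and~\ref{sec:main}, constants may depend on $d$, $\alpha$, and the realization of $\mu$. In Section~\ref{sec:hardy} they depend only on $d$. The side length of a cube $Q$ is $\ell(Q)$. We repeatedly use McDiarmid's inequality \cite{McD}: if $F$ is a real function of $n$ independent random variables, and changing one variable changes $F$ by at most $L$, then
\begin{equation}\label{eq:mcd}
 \PP\{F-\EE F>t\}\leq\exp\big(-2t^2/(nL^2)\big),\qquad t>0.
\end{equation}

\section{Construction of the measure}\label{sec:measure}

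\subsection{Fractal percolation}\label{sec:percolation}

Fix $d/2<\alpha<d$, and set
$$
 p:=2^{\alpha-d},\qquad \eta:=\frac{2\alpha-d}5>0.
$$
Let $\cK_0:=\{[0,1]^d\}$. Given a family $\cK_j$ of closed dyadic cubes of side $2^{-j}$, form $\cK_{j+1}$ by keeping each of their dyadic children independently with probability $p$. Let $\chi_Q\in\{0,1\}$ indicate whether the child $Q$ is kept, and let $z_Q$ be the lower corner of $Q$. Define
$$
 K_j:=\bigcup_{Q\in\cK_j}Q,\qquad K:=\bigcap_jK_j,\qquad w_j:=p^{-j}\one_{K_j}.
$$
The functions $w_j$ form a nonnegative martingale, and the masses $\|w_j\|_1=2^{-j\alpha}\#\cK_j$ have bounded second moments. Hence $w_j\,dx$ converges weakly, almost surely, to a measure $\mu$ on $K$, called the \emph{natural measure}. Its total mass has a finite second moment, and $\EE\mu$ is Lebesgue measure on $[0,1]^d$. In particular, $\mu\neq0$ with positive probability. Almost surely,
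\begin{equation}\label{eq:cover}
 \#\cK_j\lesssim2^{j\alpha},\qquad\text{and so}\qquad
 |Q+K|\lesssim\ell(Q)^{d-\alpha}\quad\text{whenever }\ell(Q)\leq1.
\end{equation}

For a measure $\nu$ and a compact set $E$, put
$$
 I(\nu):=\iint|y-z|^{\alpha-d}\,d\nu(y)\,d\nu(z),\qquad
 \Capa(E):=\sup_\nu I(\nu)^{-1},
$$
where the supremum is over probability measures on $E$. Lyons' theorem \cite{Lyons}, in the Euclidean form given by Peres \cite{Peres}, states that $\PP\{K\cap E\neq\emptyset\}\simeq\Capa(E)$ for compact $E\subseteq[0,1]^d$, with constants depending only on $d$ and $\alpha$. We apply it to the sets $(x-E)\cap[0,1]^d$, integrate in $x$, and rescale. The result is
\begin{equation}\label{eq:lyons}
 \EE|E+2^{-j}K|\lesssim2^{-j\alpha}\Capa(E)
\end{equation}
for every compact subset $E$ of a closed cube of side $2^{-j}$.

\subsection{Fourier decay and correlations}

Estimates of the following kind are familiar for random measures; see Shmerkin and Suomala \cite{SS}. We prove the version that we need. Let
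$$
 \omega_j(x):=\int w_j(y)w_j(y+x)\,dy,
$$
which is supported in $[-1,1]^d$.

\begin{lem}\label{lem:correlation}
Almost surely, \eqref{eq:decay} holds for every $\varepsilon<\min\{\alpha/2,1\}$. Moreover, $\omega_j$ has Lipschitz constant $\lesssim2^{j(d+1)}$, and for $l\geq j\geq0$,
\begin{equation}\label{eq:omega}
 \omega_l(x)\lesssim|x|^{\alpha-d},\qquad
 |\omega_l(x)-\omega_j(x)|\lesssim
 |x|^{\alpha-d}\big(2^{-\eta j}+\one_{\{|x|_\infty<2^{-j}\}}\big).
\end{equation}
\end{lem}

\begin{proof}
Condition on $\cK_j$. The Fourier transform of $w_{j+1}-w_j$ is
$$
 p^{-j-1}\,\widehat{\one_{[0,2^{-j-1}]^d}}(\xi)\sum_Q(\chi_Q-p)e^{-2\pi iz_Q\cdot\xi},
$$
where $Q$ runs over the children of the cubes in $\cK_j$. The sum is $2^{j+1}$-periodic in each variable and has Lipschitz constant $\lesssim2^{jd}$. Apply \eqref{eq:mcd} to its real and imaginary parts on a $2^{-jd}$-net of a period. By the Borel--Cantelli lemma and \eqref{eq:cover}, the sum is almost surely $\lesssim\sqrt{j+1}\,2^{j\alpha/2}$ for all $j$ and $\xi$. Therefore
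$$
 |\widehat{w_{j+1}}(\xi)-\widehat{w_j}(\xi)|
 \lesssim\sqrt{j+1}\,2^{-j\alpha/2}\min\{1,2^j/|\xi|\}.
$$
Summing in $j$ gives the Fourier decay.

Next let $x\in2^{-j-1}\Z^d$ be nonzero. Let $\mathcal S$ be the set of dyadic cubes $Q$ of side $2^{-j-1}$ such that $Q$ and $Q+x$ lie in $K_j$. Since $p^{-2j}2^{-jd}=2^{-5\eta j}$,
$$
 \omega_j(x)=2^{-d-5\eta j}\#\mathcal S,\qquad
 \omega_{j+1}(x)-\omega_j(x)
 =2^{-d-5\eta j}\sum_{Q\in\mathcal S}\big(p^{-2}\chi_Q\chi_{Q+x}-1\big).
$$
The last sum has conditional mean zero. It involves at most $2\#\mathcal S$ variables, each of which occurs in at most two terms. By \eqref{eq:mcd}, its absolute value is at most $C\sqrt{(j+1)\#\mathcal S}$ outside an event of probability $2^{-j(d+1)}$. Only $O(2^{jd})$ points $x$ are relevant. Thus, almost surely, for all $j$ and all such $x$,
\begin{equation}\label{eq:increment}
 |\omega_{j+1}(x)-\omega_j(x)|
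 \lesssim\sqrt{j+1}\,2^{-5\eta j/2}\omega_j(x)^{1/2}
 \lesssim2^{-\eta j}\big(1+\omega_j(x)\big).
\end{equation}

On each cube of the grid $2^{-j}\Z^d$, the function $\omega_j$ is affine in each variable separately. The inequality between the two ends of \eqref{eq:increment} therefore extends, by taking convex combinations, to all $x$ with $|x|_\infty\geq2^{-j}$. Also
$$
 \|\omega_j\|_\infty=\omega_j(0)=p^{-j}\|w_j\|_1\lesssim2^{j(d-\alpha)},
$$
which gives the Lipschitz bound. Given $0<|x|_\infty\leq1$, use this last estimate up to the first index $j$ with $2^{-j}\leq|x|_\infty$, and use \eqref{eq:increment} afterwards. Since $\prod_j(1+C2^{-\eta j})<\infty$, we obtain the first bound in \eqref{eq:omega}. The second follows from the first when $|x|_\infty<2^{-j}$, and by summing \eqref{eq:increment} otherwise.
\end{proof}

\subsection{A uniform sampling inequality}

For a finitely supported $h:\Z^d\to[0,\infty)$ and a finite set $S\subset\Z^d$, define
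$$
 F(h,S):=\sum_{x\in\Z^d}\big(1-e^{-h*\one_S(x)}\big).
$$
The next lemma says that, for a random set $S$, no choice of $h$ makes $h*\one_S$ noticeably more spread out than it is on average. The reduction to finitely many $h$ uses Maurey's empirical method \cite{Pisier}.

\begin{lem}\label{lem:sampling}
Let $\Omega,D\subset\Z^d$ be finite and nonempty, let $0<\delta<1$, and suppose that
$$
 \#D\leq n\leq V,\qquad 2\leq\#(\Omega+D)\leq V,\qquad 4V\log V\leq\delta^4n^2.
$$
Form $S\subseteq D$ by keeping each point independently with probability $p$. With probability at least $1-e^{-\delta^2n}$, every $h\geq0$ supported in $\Omega$ satisfies
\begin{equation}\label{eq:sampling}
 F(h,S)\leq\EE F(h,S)+3\delta n\|h\|_{\ell^1}.
\end{equation}
\end{lem}

\begin{proof}
Put $N:=\lceil V/(\delta^2n)\rceil\leq2V/(\delta^2n)$. For $a=(a_1,\ldots,a_N)\in\Omega^N$ and an integer $1\leq r\leq N$, let
$$
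 F_{a,r}(S):=\sum_{x\in\Z^d}\min\Big\{r,\sum_{l=1}^N\one_S(x-a_l)\Big\}.
$$
Adding or removing one point of $S$ changes $F_{a,r}$ by at most $N$. By \eqref{eq:mcd}, the inequality
\begin{equation}\label{eq:finite}
 F_{a,r}(S)\leq\EE F_{a,r}(S)+\delta nN
\end{equation}
fails with probability at most $e^{-2\delta^2n}$. The number of pairs $(a,r)$ is at most $V^{2N}\leq e^{\delta^2n}$. Hence \eqref{eq:finite} holds for all of them with probability at least $1-e^{-\delta^2n}$. Fix a set $S_0$ for which this is so.

Let $h\neq0$ be given. Set $\tau:=\|h\|_{\ell^1}/N$ and $h_a:=\tau\sum_l\one_{\{a_l\}}$. The function $k\mapsto(1-e^{-\tau k})/\tau$ is increasing and concave, vanishes at zero, and has slope at most one. On $\{0,\ldots,N\}$ it therefore equals $\sum_{r=1}^Nc_r\min\{r,k\}$, where $c_r\geq0$ and $\sum_rc_r\leq1$. So \eqref{eq:finite} gives
\begin{equation}\label{eq:sparse}
 F(h_a,S_0)\leq\EE F(h_a,S)+\delta n\|h\|_{\ell^1}
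 \qquad\text{for every }a\in\Omega^N.
\end{equation}

Now choose $a_1,\ldots,a_N$ independently with law $h/\|h\|_{\ell^1}$, and write $\EE_a$ for the corresponding expectation. Then $\EE_ah_a=h$. For every fixed $T\subseteq D$, independence gives
$$
 \EE_a\|(h_a-h)*\one_T\|_{\ell^2}^2\leq N\tau^2\#T\leq\frac nN\|h\|_{\ell^1}^2.
$$
These convolutions are supported in $\Omega+D$. By the Cauchy--Schwarz inequality,
$$
 \EE_a|F(h_a,T)-F(h,T)|
 \leq\EE_a\|(h_a-h)*\one_T\|_{\ell^1}
 \leq\sqrt{\frac{Vn}N}\,\|h\|_{\ell^1}
 \leq\delta n\|h\|_{\ell^1}.
$$
Average \eqref{eq:sparse} over $a$, and use this bound with $T=S_0$ on the left and $T=S$ on the right. This yields \eqref{eq:sampling} for $S_0$.
\end{proof}

\subsection{The capacity estimate}

\begin{prop}\label{prop:capacity}
Almost surely, for every bounded, compactly supported $g\geq0$ and every $j\geq0$,
\begin{equation}\label{eq:capacity}
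 \int_{\R^d}\min\{1,g*\mu\}\,dx
 \lesssim\sum_{\ell(Q)=2^{-j}}\Capa\big(\supp(g\one_Q)\big)+2^{-\eta j}\|g\|_1.
\end{equation}
The sum is over dyadic cubes, and the constant is independent of $g$ and $j$.
\end{prop}

\begin{proof}
The left side is subadditive in $g$ and invariant under translations. We may thus assume that $g$ vanishes outside $[0,1)^d$.

\smallskip
\noindent\textbf{Step 1: A martingale.}
Let $(\mu',K')$ be an independent copy of $(\mu,K)$, and define the deterministic function
$$
 h_j(x):=-\log\EE e^{-Y_j(x)},\qquad\text{where}\quad Y_j:=2^{-j\alpha}g*\mu'_{-j}.
$$
It is supported in $[0,2]^d$. Jensen's inequality gives $0\leq h_j\leq\EE Y_j$, so
\begin{equation}\label{eq:hmass}
 \|h_j\|_1\leq2^{-j\alpha}\|g\|_1.
\end{equation}
Given $\cK_j$, the measure $\mu$ is a sum of independent copies of $2^{-j\alpha}\mu'_{-j}$, translated by $z_Q$ for $Q\in\cK_j$. Therefore
$$
 \Phi_j(g):=\int_{\R^d}\Big(1-\exp\Big(-\sum_{Q\in\cK_j}h_j(x-z_Q)\Big)\Big)\,dx
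$$
is the conditional expectation of $\int(1-e^{-g*\mu})$ given the first $j$ generations. In particular, $\Phi_j(g)$ is the average of $\Phi_{j+1}(g)$ over the choice of $\cK_{j+1}$. This last identity involves only finitely many configurations, each of positive probability, so it has no exceptional set depending on $g$.

Since $h_j\geq\EE(1-e^{-Y_j})$, we also have
$$
 \|\EE Y_j-h_j\|_1\leq\int\EE Y_j^2\,dx\lesssim4^{-j\alpha}\|g\|_\infty\|g\|_1.
$$
Moreover, $\sum_{Q\in\cK_j}(\EE Y_j)(x-z_Q)=g*w_j(x)$. Whenever $w_j\,dx$ converges weakly to $\mu$, we have \eqref{eq:cover}, and $g*w_j\to g*\mu$ in $L^1$ for every $g\in L^1$. On this event,
\begin{equation}\label{eq:limit}
 \lim_{j\to\infty}\Phi_j(g)=\int(1-e^{-g*\mu})\,dx
 \qquad\text{for all }g\text{ under consideration}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: Uniform control of the increments.}
Condition on $\cK_j\neq\emptyset$. Let $D\subset\Z^d$ consist of the points $2^{j+1}z_Q$, where $Q$ is a child of a cube in $\cK_j$. Let $S\subseteq D$ correspond to $\cK_{j+1}$. For $x\in[0,2^{-j-1})^d$, put
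$$
 h^x(a):=h_{j+1}(x+2^{-j-1}a),\qquad a\in\Z^d.
$$
This function is supported in $\Omega:=\{0,\ldots,2^{j+2}\}^d$, and
$$
 \Phi_{j+1}(g)=\int_{[0,2^{-j-1})^d}F(h^x,S)\,dx.
$$
We use Lemma~\ref{lem:sampling} with
$$
 V:=2^{(j+3)d},\qquad n:=j2^{j\alpha},\qquad\delta:=j^{-1}2^{-\eta j}.
$$
Here $\delta^4n^2=j^{-2}2^{j(d+\eta)}$, so the hypotheses hold for large $j$, provided that $\#D\leq n$. By \eqref{eq:cover}, almost surely $\#D\leq n$ for all large $j$. The probabilities $e^{-\delta^2n}$ are summable. Hence, almost surely, \eqref{eq:sampling} holds for all $h$ and all $j\geq j_0$, where $j_0$ depends only on the realization.

Apply it to $h^x$, integrate in $x$, and use \eqref{eq:hmass}. We obtain
$$
 \Phi_{j+1}(g)\leq\Phi_j(g)+C2^{-\eta j}\|g\|_1
$$
for $j\geq j_0$. This is trivial if $\cK_j=\emptyset$. It also holds for $j<j_0$ with a larger constant, because $0\leq\Phi_j(g)\lesssim\|g\|_1$. By \eqref{eq:limit},
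\begin{equation}\label{eq:compare}
 \int(1-e^{-g*\mu})\,dx\leq\Phi_j(g)+C2^{-\eta j}\|g\|_1,\qquad j\geq0.
\end{equation}

\smallskip
\noindent\textbf{Step 3: Estimate of $\Phi_j(g)$.}
The function $t\mapsto1-e^{-t}$ is subadditive, and $Y_j$ vanishes outside $\supp g+2^{-j}K'$. Thus \eqref{eq:cover} and \eqref{eq:lyons} give
$$
 \Phi_j(g)\leq\#\cK_j\int\EE(1-e^{-Y_j})\,dx
 \lesssim2^{j\alpha}\,\EE|\supp g+2^{-j}K'|
 \lesssim\sum_{\ell(Q)=2^{-j}}\Capa\big(\supp(g\one_Q)\big).
$$
Since $\min\{1,t\}\simeq1-e^{-t}$, this and \eqref{eq:compare} prove \eqref{eq:capacity}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a realization for which \eqref{eq:cover} and the conclusions of Lemma~\ref{lem:correlation} and Proposition~\ref{prop:capacity} hold. By homogeneity, it is enough to prove
\begin{equation}\label{eq:goal}
 |\{M_\mu f>3\}|\lesssim\|f\|_1,\qquad f\geq0.
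\end{equation}
A maximum over finitely many $k$ is continuous on $L^1$. We may therefore assume that $f$ is a finite linear combination of indicators of dyadic cubes of one side length $2^{i_0}$. We call these cubes \emph{cells}. In this section all cubes are dyadic and half open.

\subsection{Decomposition of $f$}

We adapt the decompositions of \cite{STW,CK}, replacing the density on a single cube by a potential. For a finite union of cells $A$ and $i\geq i_0$, define
$$
 U_i^A(y):=2^{-i\alpha}\sum_{\substack{Q\ni y\\ \ell(Q)\leq2^i}}\ell(Q)^{\alpha-d}\int_{Q\cap A}f.
$$
This function is constant on each cell. The corresponding energy is
$$
 \mathcal E_i(A):=\int_AU_i^Af
 =2^{-i\alpha}\sum_{\ell(Q)\leq2^i}\ell(Q)^{\alpha-d}\Big(\int_{Q\cap A}f\Big)^2.
$$
Call $A$ \emph{$i$-heavy} if $U_i^A\geq1$ on $A$. A union of $i$-heavy sets is $i$-heavy, and for large $i$ only the empty set is $i$-heavy. Working downwards from large $i$ to $i=i_0$, let $A_i$ be the largest $i$-heavy subset of
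$$
 B_i:=\{f>0\}\setminus\bigcup_{i'>i}A_{i'}.
$$
Put $f_i:=f\one_{A_i}$ and $f_*:=f-\sum_if_i$. A cell on which $f\geq1$ is $i_0$-heavy, so $0\leq f_*\leq1$. Let $g_i$ be obtained by averaging $f_i$ over each cube of side $2^i$, and put $b_i:=f_i-g_i$.

\begin{lem}\label{lem:energy}
For every $i\geq i_0$,
\begin{equation}\label{eq:density}
 \int_Q\sum_{i'\leq i}f_{i'}\lesssim|Q|\qquad\text{if }\ell(Q)\geq2^i.
\end{equation}
Moreover, $u_i:=f_i+g_i$ satisfies
\begin{equation}\label{eq:energy}
 \iint_{|y-z|\leq r}|y-z|^{\alpha-d}u_i(y)u_i(z)\,dy\,dz\lesssim r^\alpha\|f_i\|_1
 \qquad\text{if }r\geq2^i.
\end{equation}
\end{lem}

\begin{proof}
By the maximality of $A_{i+1}$, the set $B_i$ has no nonempty $(i+1)$-heavy subset. So every nonempty union of cells $A\subseteq B_i$ contains a cell $P$ on which $U_{i+1}^A<1$. Removing $P$ lowers $\mathcal E_{i+1}(A)$ by at most $2\int_PU_{i+1}^Af\leq2\int_Pf$. Removing cells one at a time, we find that
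\begin{equation}\label{eq:light}
 \mathcal E_i(A)\leq2^\alpha\mathcal E_{i+1}(A)\lesssim\int_Af,\qquad A\subseteq B_i.
\end{equation}
If $\ell(Q)=2^i$ and $A=B_i\cap Q$, the left side is at least $|Q|^{-1}(\int_Af)^2$. This proves \eqref{eq:density}. In particular, $g_i\lesssim1$.

Splitting according to the dyadic size of $|y-z|$, and using the Cauchy--Schwarz inequality for neighboring cubes, we bound the left side of \eqref{eq:energy} by a constant times
$$
 \sum_{\ell(Q)\leq r}\ell(Q)^{\alpha-d}
 \Big[\Big(\int_Qf_i\Big)^2+\Big(\int_Qg_i\Big)^2\Big].
$$
The terms with $f_i$ and $\ell(Q)\leq2^i$ contribute $2^{i\alpha}\mathcal E_i(A_i)\lesssim2^{i\alpha}\|f_i\|_1$, by \eqref{eq:light}. In all other terms the integral is $\lesssim|Q|$. They contribute $\lesssim\sum_{2^l\leq r}2^{l\alpha}\|f_i\|_1\lesssim r^\alpha\|f_i\|_1$.
\end{proof}

Let $g:=f_*+\sum_ig_i$. Since $f_*$ and the $g_i$ are nonnegative,
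\begin{equation}\label{eq:split}
 M_\mu f\leq M_\mu g+\sup_k\Big|\sum_{i\leq k}b_i*\mu_k\Big|
 +\sum_i\sum_{k<i}f_i*\mu_k=:T_1+T_2+T_3.
\end{equation}
We show that $|\{T_l>1\}|\lesssim\|f\|_1$ for $l=1,2,3$.

\subsection{The large scales}

\noindent\textit{\underline{Estimate of $T_1$}}.
The function $g_i$ is constant on cubes of side $2^i$. On each such cube, $g_{i'}$ and $f_{i'}$ have the same integral if $i'\leq i$. Hence \eqref{eq:density} gives
$$
 \Big\|\sum_ig_i\Big\|_2^2\leq2\sum_i\int g_i\sum_{i'\leq i}f_{i'}\lesssim\sum_i\|g_i\|_1\leq\|f\|_1.
$$
Thus $\|g\|_2^2\lesssim\|f\|_1$. By \eqref{eq:decay} and \cite{DR}, $M_\mu$ is bounded on $L^2$, so $|\{T_1>1\}|\lesssim\|f\|_1$.

\medskip
\noindent\textit{\underline{Estimate of $T_2$}}.
We claim that, for some $c>0$,
\begin{equation}\label{eq:large}
 \|b_i*\mu_{i+s}\|_2^2\lesssim2^{-cs}\|f_i\|_1,\qquad s\geq0.
\end{equation}
The decomposition commutes with dyadic dilations, so we may take $i=-s$. By Plancherel's theorem and dominated convergence,
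$$
 \|b_i*\mu\|_2^2=\lim_{l\to\infty}\iint\omega_l(y-z)b_i(y)b_i(z)\,dy\,dz.
$$
Put $j:=\lfloor s/(2d+2)\rfloor$, and write $\omega_l=\omega_j+(\omega_l-\omega_j)$. The function $b_i$ has mean zero on every cube $Q$ of side $2^{-s}$, and $\int_Q|b_i|\lesssim|Q|$. The Lipschitz bound and the bounded support of $\omega_j$ give
$$
 \|\omega_j*b_i\|_\infty\lesssim2^{-s}2^{j(d+1)}\leq2^{-s/2}.
$$
So $\omega_j$ contributes $\lesssim2^{-s/2}\|f_i\|_1$. Since $|b_i|\leq u_i$, the bounds \eqref{eq:omega} and \eqref{eq:energy} show that $\omega_l-\omega_j$ contributes $\lesssim(2^{-\eta j}+2^{-\alpha j})\|f_i\|_1$. This proves \eqref{eq:large}. Consequently,
$$
 \|T_2\|_2\leq\sum_{s\geq0}\Big(\sum_i\|b_i*\mu_{i+s}\|_2^2\Big)^{1/2}\lesssim\|f\|_1^{1/2},
$$
and $|\{T_2>1\}|\lesssim\|f\|_1$.

\subsection{The small scales}

\noindent\textit{\underline{Estimate of $T_3$}}.
Put $c_0:=(1-2^{-\alpha})/3$. Let $\mathcal O$ be the union of the closed concentric triples of all cubes $Q$ with $\int_Qf\geq c_0|Q|$. Passing to maximal cubes shows that $|\mathcal O|\lesssim\|f\|_1$. We claim that
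\begin{equation}\label{eq:small}
 \int_{\R^d\setminus\mathcal O}\min\{1,f_i*\mu_{i-s}\}\,dx\lesssim2^{-\eta s}\|f_i\|_1,\qquad s\geq1.
\end{equation}

After a dilation we may take $i=s$. Since $A_i$ is $i$-heavy,
$$
 \sum_{\substack{Q\ni y\\ \ell(Q)\leq2^s}}\ell(Q)^{\alpha-d}\int_Qf_i\geq2^{s\alpha},\qquad y\in A_i.
$$
For each such $y$, one of the ranges
$$
 1\leq\ell(Q)\leq2^s,\qquad 2^{-s}<\ell(Q)<1,\qquad\ell(Q)\leq2^{-s}
$$
contributes at least $2^{s\alpha}/3$. Partition $A_i$ accordingly into sets $E_1,E_2,E_3$. By subadditivity, we may treat the functions $f\one_{E_l}$ separately.

\smallskip
\noindent$\bullet$ Each $y\in E_1$ lies in a cube with $\ell(Q)\geq1$ and $\int_Qf_i\geq c_0|Q|$. Therefore $E_1+K\subseteq\mathcal O$, and $E_1$ contributes nothing.

\smallskip
\noindent$\bullet$ Each $y\in E_2$ lies in a cube with $\ell(Q)<1$ and $\ell(Q)^{d-\alpha}\leq3s2^{-s\alpha}\int_Qf_i$. Summing \eqref{eq:cover} over the maximal such cubes, we get
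$$
 |E_2+K|\lesssim s2^{-s\alpha}\|f_i\|_1.
$$

\noindent$\bullet$ Let $\ell(Q)=2^{-s}$. The sum of $\ell(Q')^{\alpha-d}$ over the cubes $Q'$ containing both $y$ and $z$ is $\lesssim|y-z|^{\alpha-d}$. Hence
$$
 \int_Q|y-z|^{\alpha-d}f_i(z)\,dz\gtrsim2^{s\alpha},\qquad y\in E_3\cap Q.
$$
This potential is continuous, so the bound holds on the closure of $E_3\cap Q$. Integrate it against a probability measure $\nu$ on that closure. The Riesz kernel is positive definite, so $2^{2s\alpha}\lesssim I(\nu)I(f_i\one_Q\,dx)$. By \eqref{eq:energy},
$$
 \sum_{\ell(Q)=2^{-s}}\Capa\big(\overline{E_3\cap Q}\big)
 \lesssim2^{-2s\alpha}\sum_{\ell(Q)=2^{-s}}I(f_i\one_Q\,dx)
 \lesssim2^{-s\alpha}\|f_i\|_1.
$$
Proposition~\ref{prop:capacity}, with $j=s$, now gives
$$
 \int\min\{1,(f\one_{E_3})*\mu\}\,dx\lesssim(2^{-s\alpha}+2^{-\eta s})\|f_i\|_1.
$$

Since $\eta<\alpha$, the three cases prove \eqref{eq:small}. If $T_3(x)>1$, then $\sum_i\sum_{k<i}\min\{1,f_i*\mu_k(x)\}\geq1$. Summing \eqref{eq:small} over $i$ and $s$ therefore yields
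$$
 |\{T_3>1\}|\lesssim|\mathcal O|+\sum_i\|f_i\|_1\lesssim\|f\|_1.
$$

By \eqref{eq:split}, this proves \eqref{eq:goal}. For the last assertion of the theorem, take a realization with $\mu\neq0$ and normalize it. Its support has dimension at most $\alpha$ by \eqref{eq:cover}. The dimension is at least $\alpha$, because \eqref{eq:omega} gives $\iint|y-z|^{-s}\,d\mu\,d\mu<\infty$ for $0<s<\alpha$. Almost everywhere convergence follows from \eqref{eq:weak}, the density of continuous functions in $L^1$, and the compact support of $\mu$. \qed

\section{Proof of Theorem \ref{thm:hardy}}\label{sec:hardy}

In both parts, cancellation is placed in variables where the operator cannot use it. What remains is a problem about nonnegative functions in the plane. By a \emph{density} we mean a compactly supported, Riemann integrable function $g\geq0$ on $\R^2$ with integral one. Constants in the notation $O(\cdot)$ and rates in $o(1)$ may depend on all the data fixed so far.

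We shall bound level sets from below by the following consequence of the Cauchy--Schwarz inequality. If $u\geq0$, $\int u\geq a$, and $|\{u>0\}|\leq S$, then
\begin{equation}\label{eq:pz}
 \Big|\Big\{u>\frac a{2S}\Big\}\Big|\geq\frac{a^2}{4\|u\|_2^2}.
\end{equation}

\subsection{Concentration in a prescribed interval of directions}

For a density $g$ and $b\in[-1,1]$, define
$$
 P_bg(u):=\int_\R g(t,u+bt)\,dt,\qquad e_g(b):=\|P_bg\|_2^2,\qquad
 s_g(b):=|\{y_2-by_1:y\in\supp g\}|.
$$
The next lemma is a quantitative relative of Falconer's theorem on prescribed projections \cite{Falconer}. The formula in its proof comes from the Besicovitch sets of Sawyer \cite{Sawyer} and Keich \cite{Keich}.

\begin{lem}\label{lem:block}
Every closed interval $J\subseteq[-1,1]$ has a closed subinterval $J'$, with $|J'|=|J|/14$, for which the following holds. Given $H,\varepsilon>0$, there is a continuous density $\nu$ such that
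$$
 s_\nu\lesssim H^{-1}\ \text{ on }J',\qquad
 \int_Je_\nu(b)\,db\lesssim H|J|,\qquad
 e_\nu\leq\varepsilon\ \text{ on }[-1,1]\setminus J.
$$
\end{lem}

\begin{proof}
Let $t=t(b)$ be an affine function mapping $J$ onto $[-1,1]$, and let $J'$ correspond to $0\leq t\leq1/7$. For a large integer $N$ and $v\in\{0,1\}^N$, put
$$
 L_v(t):=\sum_{k=1}^Nv_k2^{-k}c_k(t),\qquad c_k(t):=4t-(t+1)\frac kN.
$$
There is a point $y^v\in\R^2$ with $y^v_2-by^v_1=L_v(t(b))$ for all $b$. Let $\nu_0$ be the average of $2^N$ copies of a fixed continuous probability bump, rescaled to radius $2^{-N}$ and centered at these points. Then
\begin{equation}\label{eq:pairs}
 e_{\nu_0}(b)\lesssim2^{-N}\#\{(v,v'):|L_v(t)-L_{v'}(t)|\leq C2^{-N}\}.
\end{equation}

\noindent$\bullet$ Suppose that $0\leq t\leq1/7$, and put $k_0:=\lfloor4Nt/(t+1)\rfloor\leq N/2$. For $k>k_0$ we have $|c_k(t)|\lesssim(k-k_0)/N$. The numbers $L_v(t)$ thus lie in $2^{k_0}$ intervals of length $\lesssim2^{-k_0}/N$. Hence $s_{\nu_0}(b)\lesssim1/N$.

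\noindent$\bullet$ Suppose that $|t|\geq1$. Then $0\leq(t+1)/(4t)\leq1/2$. The $c_k(t)$ have one sign, and their moduli are nonincreasing and at least $2$. If $v$ and $v'$ first differ at the index $k$, it follows that $|L_v(t)-L_{v'}(t)|\geq|c_k(t)|2^{-N}\geq2^{1-N}$. So $e_{\nu_0}(b)\lesssim1$.

\noindent$\bullet$ Let $v\neq v'$ and $n:=\sum_k(v_k-v_k')2^{N-k}$. The affine function $L_v-L_{v'}$ equals $-4n2^{-N}$ at $t=-1$. The condition in \eqref{eq:pairs} therefore holds on a subset of $[-1,1]$ of measure $\lesssim1/|n|$. For fixed $v$, the integers $n$ are distinct, nonzero, and less than $2^N$ in modulus. Hence $\int_Je_{\nu_0}\lesssim N|J|$.

Dilating $\nu_0$ by the factor $N/H$ multiplies $s_{\nu_0}$ by $N/H$ and $e_{\nu_0}$ by $H/N$. For large $N$, this gives the required density.
\end{proof}

Below, $\nu^\rho(y):=\rho^{-2}\nu(y/\rho)$.

\subsection{Proof of Theorem \ref{thm:hardy}(a)}

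Fix a large integer $m$, and put $J_k:=[2^{-k-1},2^{-k}]$ for $1\leq k\leq m$.

\smallskip
\noindent\textbf{Step 1: A planar density.}
Let $\nu_k$ be given by Lemma~\ref{lem:block} with $J=J_k$, $H=4^{-k}$, and $\varepsilon=4^{-m}/m$. Set
$$
 \cL(g):=\int_{2^{-m-1}}^{1/2}b^{-2}e_g(b)\,\frac{db}b,
$$
so that $\cL(\nu_k)\lesssim1$. Start with $g=\nu_1$. For $k=2,\ldots,m$ in turn, replace $g$ by
$$
 g':=\frac1N\sum_{l=1}^N\nu_k^{1/N}(\,\cdot-Y_l),
$$
where $N$ is large and the $Y_l$ are independent with density $g$. Expanding the square and using Young's inequality for the off-diagonal terms, we get $\EE e_{g'}\leq e_g+e_{\nu_k}$. Choose a realization with $\cL(g')\leq\cL(g)+\cL(\nu_k)$.

We always have $s_{g'}\leq s_{\nu_k}$. Also $\supp g'$ lies in an $O(1/N)$-neighborhood of $\supp g$. So, for large $N$, the integrals of $s_g$ over the earlier intervals $J_i'$ increase by as little as we wish. We end with a continuous density $g$ such that
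$$
 \int_{\bigcup_kJ_k'}\big(b^{-2}e_g(b)+b^2s_g(b)\big)\frac{db}b\lesssim m.
$$
The domain has $db/b$ measure $\simeq m$. On at least half of it, $e_g(b)\lesssim b^2$ and $s_g(b)\lesssim b^{-2}$. For those $b$, \eqref{eq:pz} gives $|\{P_bg>cb^2\}|\gtrsim b^{-2}$. Thus
\begin{equation}\label{eq:planar}
 \int_{2^{-m-1}}^{1/2}|\{u:P_bg(u)>cb^2\}|\,b\,db\gtrsim m.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The test function.}
Let $\rho$ be small, put $r:=\rho^{3/4}$, and define
$$
 f(x):=\big(\one_{[0,r]}-\one_{[-r,0)}\big)(x_1)\,g^\rho(x_2,x_3)\prod_{j=4}^d\one_{[-1,1]}(x_j).
$$
Cut the variables $x_2,\ldots,x_d$ into boxes with sides $2r^2,\ldots,2r^d$. Each resulting piece of $f$ has mean zero in $x_1$, so it is a multiple of an atom. The sum of the coefficients is $2r$ times an upper Riemann sum in these variables. Since $r^2/\rho\to0$, we have $\|f\|_{H^1_\gamma}\lesssim r$ for small $\rho$.

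Let $(b,u)$ range over the bounded set measured in \eqref{eq:planar}, and put $\tau:=2b/3$. Consider the points $x$ with
$$
 x_1-\tau\in[r/4,3r/4],\qquad x_2=\tau^2,\qquad x_3=\tau^3+\rho u,\qquad |x_j|\leq1/2\quad(j\geq4).
$$
Since $dx_2\,dx_3=2\tau\rho\,d\tau\,du$, they form a set of measure $\gtrsim r\rho m$.

For such $x$, the condition $f(x-\gamma(t))\neq0$ forces $|t-\tau|\leq2r$ and $t^2-\tau^2=O(\rho)$. Hence $t-\tau=O(\rho)=o(r)$, and the factors of $f$ other than $g^\rho$ equal one. In particular, $f(x-\gamma(t))\geq0$ for all $t$. The substitution $\tau^2-t^2=\rho y$ gives $\tau^3-t^3=\rho by+O(\rho^2)$. Therefore, uniformly as $\rho\to0$,
$$
 \int_\R f(x-\gamma(t))\,dt=\frac{P_bg(u)+o(1)}{2\tau\rho}\gtrsim\frac\tau\rho.
$$
It follows that $\mathcal H_\gamma f(x)\gtrsim1/\rho$. Choosing $2\tau\leq2^k<4\tau$, we also get $\mathcal M_\gamma f(x)\gtrsim1/\rho$. Both functions have weak $L^1$ quasi-norm $\gtrsim rm\gtrsim m\|f\|_{H^1_\gamma}$. As $m$ is arbitrary, part (a) follows. \qed

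\subsection{Proof of Theorem \ref{thm:hardy}(b)}

With isotropic dilations, all scales see the same directions, so the scales must be distinguished by curvature. Our use of finely interlaced sets of directions for this purpose is in the spirit of Mattila's construction in \cite{Mattila}. Let $\sigma_R$ be normalized arclength on the circle of radius $R$, and put $\sigma:=\sigma_1$. For continuous, compactly supported $\nu$ and fixed $R$,
\begin{equation}\label{eq:flat}
 \nu^\rho*\sigma_R\big((R+\rho u)\theta\big)
 =\frac1{2\pi R\rho}\Big(\int_{\{y\cdot\theta=u\}}\nu+o(1)\Big)
 \qquad\text{as }\rho\to0,
\end{equation}
uniformly for $\theta\in\SSS^1$ and bounded $u$.

\begin{prop}\label{prop:circles}
For every $m\geq3$, there are a density $g$, a finite set $W$ of powers of two, and $\lambda>0$ such that
$$
 \lambda\sum_{R\in W}R\,|\{g*\sigma_R>\lambda R\}|\gtrsim m.
$$
\end{prop}

To deduce part (b), fix a nonzero, smooth, radial function $a$ on $\R^2$ with compact support and integral zero. Let $f(x,y):=a^\rho(x)g(y)$ on $\R^2\times\R^2$. Cutting the $y$ variable into squares of side $\rho$ shows that $\|f\|_{H^1(\R^4)}\lesssim1$ for small $\rho$. The line integrals of $a$ do not all vanish. By \eqref{eq:flat}, we have $|a^\rho*\sigma_R|\gtrsim1/(R\rho)$ on an annulus of area $\simeq R\rho$ near the circle of radius $R$. These annuli are disjoint for $R\in W$ when $\rho$ is small. With $\mu=\sigma\otimes\sigma$, we conclude that
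$$
 \frac\lambda\rho\,\big|\{M_\mu f>c\lambda/\rho\}\big|
 \gtrsim\lambda\sum_{R\in W}R\,|\{g*\sigma_R>\lambda R\}|\gtrsim m,
$$
which proves (b).

It remains to prove the proposition. Identify $b\in[-1,1]$ with the unit vector $(-b,1)/\sqrt{1+b^2}$, and let $\Theta\subset\SSS^1$ be the resulting arc. For $\theta\in\Theta$, the line integral in \eqref{eq:flat} is $\kappa P_b\nu(\kappa u)$, where $\kappa:=\sqrt{1+b^2}\simeq1$. For a compact set $\Gamma\subset\R^2\times\Theta$, put
$$
 g(\Gamma):=\int_\Gamma g(y)\,dy\,d\sigma(\theta),\qquad
 T_R^\Gamma g(x):=\int g(x-R\theta)\one_\Gamma(x-R\theta,\theta)\,d\sigma(\theta).
$$
Then $0\leq T_R^\Gamma g\leq g*\sigma_R$. This function has integral $g(\Gamma)$ and is supported in $\pi_R\Gamma$, where $\pi_R(y,\theta):=y+R\theta$. A \emph{box} will now mean a product $Q\times J$ of a closed square and a closed subarc of $\Theta$.

\begin{lem}\label{lem:replace}
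Let $g$ be a density, $B$ a box, and $H,\varepsilon>0$. Let $\Gamma_1,\ldots,\Gamma_n\subset\R^2\times\Theta$ be compact, and define
$$
 \cL(g):=\sum_{l=1}^nc_lR_l\|T_{R_l}^{\Gamma_l}g\|_2^2,\qquad c_l\geq0,\quad R_l\geq1.
$$
There are a density $g'$ and a compact set $B'\subseteq B$ such that, for all $l$,
$$
 |g'(\Gamma_l)-g(\Gamma_l)|<\varepsilon,\qquad g'(B')\gtrsim g(B),\qquad
 |\pi_{R_l}B'|\lesssim\frac{R_l}H\,g(B),
$$
and
\begin{equation}\label{eq:cost}
 \cL(g')\leq\cL(g)+CHg(B)\sum_{l:\ \Gamma_l\cap B\neq\emptyset}c_l+\varepsilon.
\end{equation}
\end{lem}

\begin{proof}
Write $B=Q\times J$ and $w:=\int_Qg$. We may assume that $w>0$. Take $\nu$ and $J'$ from Lemma~\ref{lem:block}, with the parameter $H$ and a small $\varepsilon'>0$. Let $Y_1,\ldots,Y_N$ be independent with density $g\one_Q/w$. Put $\rho:=w/N$ and
$$
 g':=g\one_{\R^2\setminus Q}+\rho\sum_{i=1}^N\nu^\rho(\,\cdot-Y_i),\qquad
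 B':=\Big(Q\cap\bigcup_i(Y_i+\rho\supp\nu)\Big)\times J'.
$$
As $N\to\infty$, we have $\EE g'\to g$ in $L^1$ and $L^2$. By Chebyshev's inequality, $g'(\Gamma_l)\to g(\Gamma_l)$ and $g'(B')=\sigma(J')\int_Qg'\to w\sigma(J')$ in probability.

Let $R$ be one of the $R_l$. For $y\in\supp\nu$ and $\theta\in J'$, the point $\rho y+R\theta$ has direction $\theta+O(\rho)$ and modulus $R+\rho\,y\cdot\theta+O(\rho^2)$. Polar coordinates about each $Y_i$ give
$$
 |\pi_RB'|\lesssim NR\rho\Big(\int_{J'}s_\nu(b)\,db+o(1)\Big)\lesssim\frac RH\,g(B).
$$

Finally, the function $T_R^\Gamma[\nu^\rho(\,\cdot-Y)]$ vanishes at $Y+(R+\rho u)\theta$ unless $(Y,\theta)$ is within $O(\rho)$ of $\Gamma$. So \eqref{eq:flat} gives, uniformly for $Y\in Q$,
$$
 R\rho\,\big\|T_R^\Gamma[\nu^\rho(\,\cdot-Y)]\big\|_2^2\lesssim H|J|+\varepsilon'+o(1).
$$
If the compact sets $\Gamma$ and $B$ are disjoint, the directions in $J$ do not contribute for small $\rho$, and the term $H|J|$ can be omitted. By independence,
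$$
 \EE\|T_R^\Gamma g'\|_2^2\leq\|T_R^\Gamma\EE g'\|_2^2
 +N\rho^2\sup_{Y\in Q}\big\|T_R^\Gamma[\nu^\rho(\,\cdot-Y)]\big\|_2^2.
$$
Recall that $N\rho=w$ and that $T_R^\Gamma$ is a contraction on $L^2$. For small $\varepsilon'$ and large $N$, it follows that \eqref{eq:cost} holds in expectation, with $\varepsilon/2$ in place of $\varepsilon$. The other conclusions hold with probability tending to one. Since $\cL(g')\geq0$, some realization satisfies all of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circles}]
Put $q:=2^{-m(m-1)}$ and $n:=1/(4q)$. For $1\leq j\leq n$, let
$$
 r_j:=2^{mj},\qquad W_j:=\{r_j,2r_j,\ldots,2^{m-1}r_j\},\qquad
 \beta_R:=(r_j/R)^2\quad(R\in W_j).
$$
Thus $\prod_{R\in W_j}\beta_R=q$. Let $W:=\bigcup_jW_j$. In the $j$th round we reserve a proportion $\simeq q$ of the mass, which will serve all $m$ radii in $W_j$ at once.

After round $j$, we shall have a density $g$ and disjoint compact sets $G_1,\ldots,G_j,A$, where $A$ is a finite union of disjoint boxes. They will satisfy
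\begin{equation}\label{eq:state}
 g(A)\geq(1-2jq)\sigma(\Theta),\qquad g(G_i)>cq,\qquad
 |\pi_RG_i|\leq\frac CR\quad(i\leq j,\ R\in W_i),
\end{equation}
and
\begin{equation}\label{eq:statecost}
 \cL_j:=\sum_{i\leq j}\sum_{R\in W_i}\frac{\|T_R^{G_i}g\|_2^2}{q^2R}
 +\sum_{i>j}\sum_{R\in W_i}\frac{R\|T_R^Ag\|_2^2}{r_i^2}\leq Cm(j+1),
\end{equation}
with absolute constants. For $j=0$, take $g=\one_{[0,1]^2}$ and $A=[0,1]^2\times\Theta$, and use $\|g*\sigma_R\|_2^2\lesssim1/R$. Suppose that round $j-1$ has been completed.

\smallskip
\noindent\textbf{Step 1: Concentration.}
Apply Lemma~\ref{lem:replace} to each box of $A$ in turn, with $H=r_j^2$, $\cL=\cL_{j-1}$, and a very small $\varepsilon$. At each application, include all boxes of $A$ and all previously obtained sets $B'$ among the $\Gamma_l$, with coefficient zero. Their masses, and those of $A$ and the $G_i$, then change by as little as we wish.

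Continue to write $g$ for the resulting density, and let $A'\subseteq A$ be the union of the sets $B'$. Then
$$
 g(A')\gtrsim1,\qquad|\pi_RA'|\lesssim R/r_j^2\quad(R\in W_j).
$$
The sets $G_i$ do not meet the boxes of $A$. So \eqref{eq:cost} shows that $\cL_{j-1}$ has increased by at most $Cr_j^2\sum_{i\geq j}mr_i^{-2}\lesssim m$.

\smallskip
\noindent\textbf{Step 2: Choice of $G_j$.}
For a small $\tau>0$, define
$$
 E_R:=\{x\in\R^2:\tau^{-R}x_1\in\Z+[0,\beta_R]\},\qquad
 G_j:=A'\cap\bigcap_{R\in W_j}\pi_R^{-1}(E_R).
$$
As $\tau\to0$, the function $\one_{E_R}$ tends weak-$*$ to $\beta_R$. For fixed $x$ and $R\in W_j$, the function
$$
 \theta\mapsto\prod_{R'\in W_j\setminus\{R\}}\one_{E_{R'}}\big(x+(R'-R)\theta\big)
$$
tends weak-$*$ to $q/\beta_R$ on $\Theta$. Indeed, $\theta_1$ is a smooth coordinate on $\Theta$, and every nontrivial integer combination of the frequencies $(R'-R)\tau^{-R'}$ tends to infinity in modulus. The claim follows from the Riemann--Lebesgue lemma and approximation by trigonometric polynomials. Consequently,
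$$
 T_R^{G_j}g=\one_{E_R}\big(q\beta_R^{-1}T_R^{A'}g+o(1)\big),
$$
where the error tends to zero pointwise and boundedly and has bounded support. Hence $g(G_j)\to q\,g(A')$, and
$$
 \frac{\|T_R^{G_j}g\|_2^2}{q^2R}\longrightarrow\frac{\|T_R^{A'}g\|_2^2}{\beta_RR}
 \leq\frac{R\|T_R^Ag\|_2^2}{r_j^2},\qquad
 |\pi_RG_j|\leq|E_R\cap\pi_RA'|\longrightarrow\beta_R|\pi_RA'|\lesssim\frac1R.
$$
Fix a sufficiently small $\tau$. Replace $A$ by a finite union of disjoint boxes in $A\setminus G_j$ that carries almost all the mass of that set. This does not increase $T_R^Ag$. Since $g(A')\leq\sigma(\Theta)$, the properties \eqref{eq:state} and \eqref{eq:statecost} now hold for $j$.

\smallskip
\noindent\textbf{Step 3: The level sets.}
After round $n$, we have $\cL_n\lesssim mn=\#W$. For at least half of the radii $R\in W$, say $R\in W_i$, the function $u:=T_R^{G_i}g$ therefore satisfies
$$
 \int u\geq cq,\qquad|\{u>0\}|\leq C/R,\qquad\|u\|_2^2\lesssim q^2R.
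$$
Put $\lambda:=cq/(2C)$. By \eqref{eq:pz}, these radii have $|\{g*\sigma_R>\lambda R\}|\gtrsim1/R$. Thus
$$
 \lambda\sum_{R\in W}R\,|\{g*\sigma_R>\lambda R\}|\gtrsim qmn=\frac m4.
$$
This proves Proposition~\ref{prop:circles}, and with it Theorem~\ref{thm:hardy}.
\end{proof}

\end{document}
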